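\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\vol}{vol}

\title[Gizatullin's problem in all Picard ranks]{A finiteness theorem for Gizatullin's problem\\ in all Picard ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

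\begin{document}

\begin{abstract}
Gizatullin asked whether every automorphism of a smooth quartic surface is induced by a Cremona transformation of $\PP^3$. We prove that, outside finitely many Picard lattices, the induced automorphisms of a quartic of Picard rank at least $3$ form a subgroup of infinite index. More generally, every projective K3 surface of Picard rank at least $3$ and large discriminant has automorphisms no nonzero power of which extends to any rationally connected threefold containing any birational model of the surface. A random automorphism has this property. The proof combines the Sarkisov program with a quasi-convexity theorem for short vectors in hyperbolic lattices.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$, and K3 surfaces are projective. For a smooth quartic $S\subset\PP^3$, let $\Cr(S)\subset\Aut(S)$ be the group of automorphisms induced by Cremona transformations of $\PP^3$. Gizatullin asked whether $\Cr(S)=\Aut(S)$. Write $\rho$ for the Picard rank of $S$.

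\subsection*{Previous results}
Oguiso \cite{Og1} gave the first counterexample, with $\rho=2$. He used a theorem of Takahashi \cite{Ta}: if all curves of degree $<16$ on $S$ are complete intersections, then every Cremona transformation preserving $S$ is linear. In \cite{Og2} he gave a positive example with $\rho=3$, and a counterexample with $\rho=2$ that works for every quartic embedding.

For $\rho=2$, Paiva and Quedo \cite{PQ} bounded the discriminant of a quartic preserved by a nonlinear Cremona transformation. Araujo, Paiva and Zikas \cite{APZ} then solved the problem for general quartics with $\rho=2$, using the volume preserving Sarkisov program of Corti and Kaloghiros \cite{CK}. In particular, they showed that $\Cr(S)=1$ whenever $\rho=2$ and $|\det\Pic S|>57$. The preprint \cite{Fano} studies the problem in other Fano threefolds, again focusing on $\rho=2$.

Araujo, Paiva and Zikas suggest that in every Picard rank the answer should be ``almost never''. For $\rho\ge3$, the negative results known to us rely on Takahashi's theorem. That theorem says nothing once $S$ contains, for example, a line.

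\subsection*{New results}
We prove ``almost never'' in all ranks.

\begin{mainthm}\label{A}
There is a finite set $\mathcal F$ of lattices such that $\Cr(S)$ has infinite index in $\Aut(S)$ for every smooth quartic $S$ with $\rho\geq3$ and $\Pic S\notin\mathcal F$. Consequently:
\begin{enumerate}
\item the smooth quartics with $\Cr(S)=\Aut(S)\neq1$ have only finitely many Picard lattices;
\item up to projective equivalence, only finitely many smooth quartics with $\rho=20$ have $\Cr(S)$ of finite index in $\Aut(S)$.
\end{enumerate}
\end{mainthm}

One might hope to do better with a singular model of higher degree, or with another threefold. Call $g\in\Aut(S)$ \emph{extendable} if there are a smooth projective rationally connected threefold $V$, a prime divisor $D\subset V$, a birational map $\nu\colon S\dashrightarrow D$, and $\phi\in\Bir(V)$ with $\phi_*D=D$ and $\phi|_D\circ\nu=\nu\circ g$. There is no condition on the degree or the singularities of $D$, and $(V,D)$ may depend on $g$.

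\begin{mainthm}\label{B}
There is a constant $d_0$ such that the following holds for every K3 surface $S$ with $|\det\Pic S|>d_0$.
\begin{enumerate}
\item If $\rho=2$, no automorphism of infinite order is extendable.
\item If $\rho\ge3$, then $S$ has an automorphism of positive entropy no nonzero power of which is extendable. In fact, a random word of length $n$ in any fixed finite symmetric generating set of $\Aut(S)$ is such an automorphism with probability tending to $1$ as $n\to\infty$.
\end{enumerate}
\end{mainthm}

Both theorems come from a new obstruction. Put $L=\Pic S$, and let $\HH$ be the hyperbolic space of classes $x\in L_\RR$ in the positive cone with $x^2=1$. Each $x\in\HH$ defines a Euclidean norm on $L_\RR$, and we consider the points where $L$ has a short vector:
\[
\|v\|_x^2=2(v\cdot x)^2-v^2,\qquad
\T_c=\{x\in\HH:\ \|v\|_x\le c\text{ for some }v\in L\setminus\{0\}\}.
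\]
An automorphism has positive entropy exactly when it acts on $\HH$ as a loxodromic isometry. It then has an axis.

\begin{mainthm}\label{C}
There is an absolute constant $c_*$ such that, for every K3 surface $S$:
\begin{enumerate}
\item the axis of every extendable automorphism of positive entropy lies in $\T_{c_*}$;
\item if two embeddings $S\hookrightarrow\PP^3$ with hyperplane classes $h,h'$ differ by a Cremona transformation, then the geodesic segment $[h/2,h'/2]$ lies in $\T_{c_*}$.
\end{enumerate}
\end{mainthm}

Section \ref{sec:ex} shows that the discriminant hypothesis in Theorem \ref{B}(2) is needed in every rank. It also gives infinitely many quartics for which $\Cr(S)$ has infinite index although its Zariski closure contains $\mathrm{SO}(L_\CC)$. We do not compute $d_0$ or list $\mathcal F$.

\subsection*{Method}
We do not classify Sarkisov links. To a Mori fibre space containing $S$ as an anticanonical divisor we attach a connected component of $\T_c$, for an absolute constant $c$, and show that no link changes it (Section \ref{sec:sark}). Log abundance and a boundedness theorem for Calabi--Yau pairs handle arbitrary $(V,D)$ (Section \ref{sec:gen}).

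On the lattice side, we show that a path in $\T_c$, however long, straightens to a geodesic in $\T_{c'}$, with $c'$ independent of $L$ (Section \ref{sec:lat}). This combines the submodularity of covolumes, as in Stuhler--Grayson reduction theory \cite{Gr}, with Gromov's local-to-global principle. Finally, for large discriminant some geodesic joining limit points of $\Aut(S)$ leaves $\T_{c'}$ (Section \ref{sec:aut}). This last step extends Nikulin's finiteness theorems for K3 surfaces with small automorphism groups \cite{Ni1,Ni2}.

We use \cite{Hu} for standard facts on K3 surfaces and \cite{KM} for the minimal model program (MMP).

\section{Short vectors in hyperbolic lattices}\label{sec:lat}

In this section $L$ is any integral lattice of signature $(1,\rho-1)$ with $2\le\rho\le20$, and $\HH$ is one sheet of $\{x^2=1\}$, with $\cosh d(x,y)=x\cdot y$. The group $\mathrm O^+(L)$ of isometries of $L$ preserving $\HH$ acts properly discontinuously on $\HH$. It has finite covolume if $\rho\ge3$. We write $N_r(A)$ for the closed $r$-neighbourhood of $A$. Each side of a geodesic triangle lies in the $1$-neighbourhood of the other two.

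We have $|v\cdot w|\le\|v\|_x\|w\|_x$. For $y\in x^\perp$ with $y^2=-1$, put
\[
x_t=x\cosh t+y\sinh t,\qquad u_\pm=(x\pm y)/\sqrt2 .
\]
The vectors $u_\pm$ are orthonormal for $\|\cdot\|_x$. If $v=\alpha u_++\beta u_-+w$ with $w\perp x,y$, then
\begin{equation}\label{flow}
\|v\|_{x_t}^2=e^{-2t}\alpha^2+e^{2t}\beta^2+\|w\|_x^2 .
\end{equation}

For a subgroup $M\subset L$, let $\vol_x(M)$ be its covolume in $M_\RR$ with respect to $\|\cdot\|_x$, with $\vol_x(0)=1$. Taking exterior powers in \eqref{flow} gives $\vol_{x_t}(M)^2=a_1e^{-2t}+a_2+a_3e^{2t}$ with $a_i\geq0$. So $\log\vol_x(M)$ is $1$-Lipschitz in $x$, and its sublevel sets are convex. In particular, $\T_c$ is a locally finite union of closed convex sets, and $N_r(\T_c)\subset\T_{ce^r}$.

In a basis $v_i$ of $M$, the Euclidean Gram matrix is $\bigl(2(v_i\cdot x)(v_j\cdot x)-v_i\cdot v_j\bigr)$. If $M$ is nondegenerate, its determinant is $|\det M|\,|2x_M^2-1|$, where $x_M$ is the projection of $x$ to $M_\RR$ along $M^\perp$. There are three cases for $M\ne0$.
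\begin{itemize}
\item $M$ is \emph{hyperbolic}, that is, contains a vector of positive square. Then $\vol_x(M)$ attains its minimum $|\det M|^{1/2}$ exactly on $\HH(M):=\HH\cap M_\RR$.
\item $M$ is negative definite. Then $\vol_x(M)$ attains its minimum on $\HH\cap M^\perp$.
\item $M$ is degenerate, with radical $\ZZ f$. Then $\vol_x(M)^2=2(f\cdot x)^2|\det(M/\ZZ f)|$, and the nonempty sublevel sets are the horoballs centred at $f$.
\end{itemize}
By Minkowski's theorem, if $M$ has rank $k>0$, it contains a nonzero vector of norm at most $\sqrt{20}\,\vol_x(M)^{1/k}$. Hence, for hyperbolic $M$,
\begin{equation}\label{mink}
\HH(M)\subset\T_c\qquad\text{if }c\ge\sqrt{20}\,|\det M|^{1/(2k)}.
\end{equation}

\begin{lemma}\label{nested}
If $0\neq M\subset N\subset L$, then every nonempty sublevel set of $\vol(M)$ meets every nonempty sublevel set of $\vol(N)$.
\end{lemma}

\begin{proof}
If $M$ is hyperbolic, so is $N$, and $\HH(M)\subset\HH(N)$. If $M$ is degenerate with radical $\ZZ f$, then either $N$ is degenerate and the two horoballs are concentric, or $N$ is hyperbolic and $\HH(N)$ enters every horoball centred at $f$.

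Let $M$ be negative definite. If $N$ is negative definite, then $N^\perp\subset M^\perp$. If $N$ is hyperbolic, then $M^\perp\cap N_\RR$ meets $\HH$. If $N$ is degenerate with radical $\ZZ f$, then $f\in M^\perp$, so $\HH\cap M^\perp$ enters every horoball centred at $f$.
\end{proof}

Fix $R\ge2$. For a nonzero primitive subgroup $M\subset L$ put
\[
\Omega_M=\{x\in\HH:\ \log\vol_x(M)\le R\,(\operatorname{rk}M)^2\},\qquad\Omega=\bigcup_M\Omega_M .
\]
The set $\Omega$ is $\mathrm O^+(L)$-invariant and is a locally finite union of closed convex sets. By Minkowski's theorem,
\begin{equation}\label{sandwich}
\T_{e^R}\subset\Omega\subset\T_{\sqrt{20}\,e^{20R}} .
\end{equation}

\begin{lemma}\label{local}
If $x,y\in\Omega$ and $d(x,y)\le2R$, then $x$ and $y$ lie in the same connected component $A$ of $\Omega$, and $[x,y]\subset N_1(A)$.
\end{lemma}

\begin{proof}
Let $x\in\Omega_M$ and $y\in\Omega_N$. If one of $M,N$ contains the other, Lemma \ref{nested} gives a point $w\in\Omega_M\cap\Omega_N$. Then $[x,w]\cup[w,y]\subset\Omega$, and the claim follows.

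Otherwise let $k,l,i,j$ be the ranks of $M$, $N$, $M\cap N$, $M+N$. Since $M$ and $N$ are primitive, $i<\min(k,l)$. Since $i+j=k+l$,
\[
i^2+j^2-k^2-l^2=2(k-i)(l-i)\ge2 .
\]
For every $z\in\HH$ we have
\[
\vol_z(M\cap N)\vol_z(M+N)\le\vol_z(M)\vol_z(N),
\]
because the isomorphism $N/(M\cap N)\to(M+N)/M$ does not increase the quotient norms. For $z\in[x,y]$, the Lipschitz bound now gives
\[
\log\vol_z(M\cap N)+\log\vol_z(M+N)\le R(k^2+l^2)+2R\le R(i^2+j^2).
\]
So either $i>0$ and $z\in\Omega_{M\cap N}$, or $\log\vol_z(M+N)\le Rj^2$. Passing to the primitive closure of $M+N$ does not increase the covolume. Thus $[x,y]\subset\Omega$.
\end{proof}

\begin{proposition}\label{qc}
There are absolute constants $R_0\ge2$ and $Q$ such that the following holds for all $R\ge R_0$, with $c(R)=\sqrt{20}\,e^{20R+Q}$.
\begin{enumerate}
\item If $x,y$ lie in a component $A$ of $\Omega$, then $[x,y]\subset N_Q(A)\subset\T_{c(R)}$.
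\item An infinite subgroup of $\mathrm O^+(L)$ stabilizes at most one component of $\Omega$.
\item If $G\subset\mathrm O^+(L)$ stabilizes a component of $\Omega$, then every geodesic joining two limit points of $G$ lies in $\T_{c(R)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $p,q\in N_1(A)$ with $d(p,q)\le2R-2$. Choose $p',q'\in A$ within distance $1$ of $p,q$. By Lemma \ref{local}, the path $[p,p']\cup[p',q']\cup[q',q]$ lies in $N_1(A)$. Its length is at most $d(p,q)+4$.

Now take a shortest path $\gamma$ from $x$ to $y$ in the closed, rectifiably connected set $N_1(A)$. By the previous paragraph, every subpath of length $\ell\le2R-2$ has endpoints at distance at least $\ell-4$. That is, $\gamma$ is a $(2R-2)$-local $(1,4)$-quasi-geodesic.

By the local-to-global principle and the stability of quasi-geodesics \cite[Ch.~3, \S1]{CDP}, there are absolute constants $\ell_0,Q_0$ such that every $\ell_0$-local $(1,4)$-quasi-geodesic in $\HH$ is within Hausdorff distance $Q_0$ of the segment joining its endpoints. Take $Q=Q_0+1$ and $R_0=\ell_0+Q+1$. The second inclusion follows from \eqref{sandwich}.

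(2) Suppose the group stabilizes $A\ni x$ and $A'\ni x'$. Choose $g$ in it with $d(x,gx)>2d(x,x')+4$. Geodesic quadrilaterals are $2$-slim, so the midpoint of $[x,gx]$ is within distance $2$ of $[x',gx']$. By (1), some points of $A$ and $A'$ are at distance at most $2Q+2\le2R$. Hence $A=A'$ by Lemma \ref{local}.

(3) Such a geodesic is a limit of segments $[g_nx,g_n'x]$, with $x$ in the component and $g_n,g_n'\in G$. Apply (1) and use that $\T_{c(R)}$ is closed.
\end{proof}

\begin{lemma}\label{escape}
Assume that $\rho\ge3$, or that $\rho=2$ and $L$ does not represent zero. If $\T_c=\HH$, then $|\det L|$ is bounded in terms of $c$.
\end{lemma}

\begin{proof}
If $\rho=2$, the line $\HH$ is covered by the locally finite family of compact intervals $\{x:\|v\|_x\le c\}$, with $v$ primitive. Two intervals belonging to independent vectors must meet. Hadamard's inequality gives $|\det L|\le c^4$.

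Let $\rho\ge3$. If $v,w\in L$ have norm $<1$ at some point, then $v^2=w^2=v\cdot w=0$, so they are proportional. The set of points where some nonzero vector has norm $<1$ is therefore a disjoint union of open horoballs, and cannot be all of $\HH$. Fix $x$ outside this set, and write $\|\cdot\|$ and $\langle\,,\rangle$ for the Euclidean structure at $x$.

Let $y$ range over the unit sphere of $x^\perp$, with its invariant probability measure, and define $u_\pm$ as above. This sphere has positive dimension. For a unit vector $n$, the affine functions $y\mapsto\langle n,u_\pm\rangle$ are not identically zero, so they vanish on null sets. By compactness there is a function $\theta$, depending only on $\rho$, with $\theta(\epsilon)\to0$ as $\epsilon\to0$, such that each set $\{y:|\langle n,u_\pm\rangle|\le\epsilon\}$ has measure at most $\theta(\epsilon)$. Choose positive numbers $\epsilon,s,\eta,t$, in this order, with
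\[
\theta(\epsilon)<\tfrac12,\qquad s=c(1+1/\epsilon),\qquad(2s+1)^{\rho}\,\theta(\eta)<\tfrac12,\qquad\eta e^t>c .
\]
They depend only on $c$ and $\rho$.

We claim that the vectors of $L$ of norm at most $ce^t$ span $L_\RR$. This gives $|\det L|\le(ce^t)^{2\rho}$. Suppose instead that they are all orthogonal, for $\langle\,,\rangle$, to a unit vector $n$. By packing, at most $(2s+1)^\rho$ vectors of $L$ have norm at most $s$. So we can choose $y$ such that
\[
|\langle n,u_+\rangle|>\epsilon,\qquad|\langle v,u_-\rangle|>\eta\quad\text{for all }v\in L\text{ with }0<\|v\|\le s .
\]
Since $x_t\in\T_c$, some nonzero $v=\alpha u_++\beta u_-+w\in L$ has $\|v\|_{x_t}\le c$. By \eqref{flow}, $\|v\|\le ce^t$ and $\|v-\alpha u_+\|\le c$. Thus $\langle v,n\rangle=0$, which gives $|\alpha|\epsilon\le c$, and so $\|v\|\le s$. But then $|\beta|>\eta$, and $\|v\|_{x_t}\geq\eta e^t>c$. This is a contradiction.
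\end{proof}

\section{Automorphism groups when the discriminant is large}\label{sec:aut}

From now on $L=\Pic S$ for a K3 surface $S$. Let $\Gamma$ be the image of $\Aut(S)$ in $\mathrm O^+(L)$; the kernel is finite. Let $W$ be the group generated by the reflections in the $(-2)$-curves, and let $P\subset\HH$ be the convex set of nef classes. We use the following standard facts (see \cite{St} and \cite[Chs.~8 and 15]{Hu}).
\begin{itemize}
\item $W\rtimes\Gamma$ has finite index in $\mathrm O^+(L)$.
\item The boundary $\partial P\subset\HH$ lies in the union of the \emph{walls} $\HH\cap C^\perp$, where $C$ is a $(-2)$-curve. Every wall meets $\partial P$.
\item $P$ is covered by the $\Gamma$-translates of a rational polyhedral subcone of the nef cone.
\end{itemize}

\begin{proposition}\label{leave}
For every $c$ there is $d(c)$ with the following property. If $\rho\ge3$ and $|\det L|>d(c)$, then $\Gamma$ is non-elementary, and some geodesic joining two limit points of $\Gamma$ is not contained in $\T_c$.
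\end{proposition}

\begin{proof}
Take $R=\max(R_0,\log c)$, so that $\T_c\subset\Omega$. By Lemma \ref{escape}, we can choose $d(c)$ so that $\T_{c(R)}\ne\HH$. The limit set of $W\rtimes\Gamma$ is all of $\partial\HH$. Proposition \ref{qc}(3) therefore shows that
\begin{equation}\label{nostab}
W\rtimes\Gamma\text{ stabilizes no component of }\Omega .
\end{equation}
The wall of a $(-2)$-curve $C$ lies in $\T_{\sqrt2}$, hence in a component $A_C$ of $\Omega$. The reflection in $C$ stabilizes $A_C$, and $\Gamma$ permutes the $A_C$. So by \eqref{nostab},
\begin{equation}\label{notall}
\text{if $S$ has $(-2)$-curves, the components $A_C$ are not all equal.}
\end{equation}

\emph{Step 1: the stabilizer $\Gamma_C$ of $A_C$ in $\Gamma$ is infinite.}
Consider the closed set
\[
K=\{x\in P:\ d(x,A_C)=1\}.
\]
By Lemma \ref{local} it is disjoint from $\Omega$, so it lies in the interior of $P$.

Suppose $K$ is bounded. Its convex hull $K'$ is then a compact subset of the interior of $P$. Since $\dim\HH\ge2$, the set $P\setminus K'$ is connected. On this set the function $d(\cdot,A_C)$ omits the value $1$, and it vanishes somewhere on $\partial P$. So it is less than $1$ on all of $\partial P$. By Lemma \ref{local}, every wall lies in $A_C$, contradicting \eqref{notall}. Hence $K$ is unbounded.

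The set $\Omega$ contains a horoball at every rational isotropic ray. A rational polyhedral subcone of the nef cone cuts out a polytope in $\HH$, which becomes bounded when horoballs at its ideal vertices are removed. Thus $K\subset P\setminus\Omega\subset\Gamma K_0$ for some compact $K_0$. As $K$ is unbounded, $\gamma A_C$ meets $N_1(K_0)$ for infinitely many $\gamma\in\Gamma$. Only finitely many components of $\Omega$ meet $N_1(K_0)$, so $\Gamma_C$ is infinite.

\emph{Step 2: $\Gamma$ is infinite and stabilizes no component.}
If $W=1$, both statements are clear. Otherwise $\Gamma$ is infinite by Step 1. If $\Gamma$ stabilized a component $A$, then $\Gamma_C$ would stabilize both $A$ and $A_C$. Proposition \ref{qc}(2) would give $A_C=A$ for all $C$, contradicting \eqref{notall}.

\emph{Step 3: $\Gamma$ is non-elementary.}
An infinite elementary subgroup of $\mathrm O^+(L)$ either fixes a nonzero isotropic vector $f\in L$ or is virtually cyclic. In the first case it stabilizes the component containing the horoball $\{x:\|f\|_x\le1\}$, contradicting Step 2. In the second case $W\neq1$, and all the $\Gamma_C$ have finite index in $\Gamma$. Any two of them have infinite intersection, so all the $A_C$ are equal by Proposition \ref{qc}(2). This contradicts \eqref{notall}.

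\emph{Step 4.}
Suppose all geodesics joining limit points of $\Gamma$ lie in $\T_c\subset\Omega$. Two geodesics with a common endpoint come arbitrarily close, so they lie in the same component. Hence all these geodesics lie in a single component. This component is $\Gamma$-invariant, contradicting Step 2.
\end{proof}

\section{An invariant of Sarkisov links}\label{sec:sark}

We write $a(E,X,D)$ for discrepancies, so that $a(D,X,D)=-1$.

\begin{definition}
A \emph{K3 pair} consists of a $\QQ$-factorial terminal rationally connected projective threefold $X$, a prime divisor $D\subset X$, and a birational map $\nu\colon S\dashrightarrow D$, such that $(K_X+D)|_D\equiv0$ and $a(E,X,D)\ge0$ for every divisorial valuation $E\ne D$. It is \emph{anticanonical} if $K_X+D\sim0$. A birational map of K3 pairs is \emph{marked} if it takes $D$ to $D'$ and $\nu$ to $\nu'$.
\end{definition}

\begin{lemma}\label{duval}
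In a K3 pair, $D$ is normal with Du Val singularities, and $\nu$ is its minimal resolution.
\end{lemma}

\begin{proof}
The pair is plt, so $D$ is normal \cite[5.51]{KM}. As $X$ has isolated singularities, adjunction gives $K_D\equiv0$. On the minimal resolution $\tilde D$ we get $K_{\tilde D}\equiv-E$ with $E\ge0$. But $K_{\tilde D}$ is effective, since $\tilde D$ is birational to $S$. Hence $E=0$ and $K_{\tilde D}\sim0$.
\end{proof}

For a $\QQ$-divisor $H$ on $X$ put $H_S=\nu^*(H|_D)\in L_\QQ$. Then $H_S\cdot H'_S=H\cdot H'\cdot D$.

Canonical Fano threefolds are bounded \cite{KMMT}. Passing to anticanonical models, we can fix positive integers $r,b$ such that every terminal threefold $Y$ with $-K_Y$ nef and big has $rK_Y$ Cartier and
\[
r^{-3}\le(-K_Y)^3\le b .
\]
Put $b_1=\max(rb,36)$ and $c_1=\sqrt{2r^3}\,b_1$. For a nonzero nef class $v\in L$ put $U_v=\{x:\|v\|_x\le c_1\}$.

Let $(X,D)$ be an anticanonical K3 pair with a Mori fibre space structure $\pi\colon X\to Z$. Since $D$ is $\pi$-ample, $S\to Z$ is surjective. We define a nonempty convex set $U(X/Z)\subset\T_{c_1}$ as follows.
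\begin{itemize}
\item If $Z$ is a point, put $H=-rK_X$ and $U(X/Z)=U_{H_S}$. It contains the point of $\HH$ proportional to $H_S$, because $H_S^2\le r^2b\le c_1^2$.
\item If $Z=\PP^1$, let $H$ be a fibre and let $U(X/Z)$ be the horoball $U_{H_S}$.
\item If $Z$ is a surface, then $S\to Z$ has degree $2$ and defines an involution $\iota\in\Aut(S)$. Since $Z$ is rational, $\iota$ acts as $-1$ on $H^{2,0}(S)$. So $L^\iota=H^2(S,\ZZ)^\iota$. This lattice is hyperbolic and $2$-elementary, hence $|\det L^\iota|\le2^{\operatorname{rk}L^\iota}$. Put $U(X/Z)=\HH(L^\iota)$. It lies in $\T_{\sqrt{40}}$ by \eqref{mink}.
\end{itemize}
In the last case, Lemma \ref{nested} gives, for a nonzero nef class $v$ pulled back from $Z$,
\begin{equation}\label{meets}
U_v\neq\emptyset\ \Longrightarrow\ U_v\cap U(X/Z)\ne\emptyset .
\end{equation}

\begin{proposition}\label{invariant}
The connected component of $\T_{c_1}$ containing $U(X/Z)$ is invariant under marked birational maps of Mori fibred anticanonical K3 pairs. In particular, it is stabilized by every automorphism of $S$ induced by a birational self-map of $X$ preserving $D$.
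\end{proposition}

\begin{proof}
A self-map inducing $g$ is a marked map from $(X,D,\nu)$ to $(X,D,\nu\circ g)$. Replacing $\nu$ by $\nu\circ g$ replaces $U(X/Z)$ by $g^*U(X/Z)$. So the second statement follows from the first.

\emph{Reduction to one link.}
Consider a marked map $(X,D)\dashrightarrow(X',D')$. A $3$-form $\omega$ with divisor $-D'$ on $X'$ has order $a(E,X',D')\ge0$ along every $E\ne D'$. So it is also a section of $K_X+D\sim0$, and the map is volume preserving.

By the main theorem of \cite{CK}, the map is a composition of Sarkisov links in which all threefolds are $\QQ$-factorial and terminal, and carry Calabi--Yau pair structures for which all the birational maps are volume preserving. On each threefold the boundary is the polar divisor of $\omega$. It is nonzero by rational connectedness, so it is the transform of $D$. Thus all these pairs are anticanonical K3 pairs, and we may assume that the map is a single link from $X/Z$ to $X'/Z'$.

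Such a link lies over a base $B$, with contractions $Z\to B\leftarrow Z'$ (possibly isomorphisms). It contains a sequence $Y_0\dashrightarrow\cdots\dashrightarrow Y_k$ of flips, flops and inverse flips, with $\rho(Y_i/B)=2$. Either $Y_0=X$, or $Z=B$ and $Y_0\to X$ is a $K$-negative divisorial contraction. The same holds for $Y_k$ and $X'$.

If $\dim B=2$, the two involutions agree, so $U(X/Z)=U(X'/Z')$. If $B=\PP^1$, let $v$ be the class of a fibre of $S\to B$. The horoball $U_v$ meets both $U(X/Z)$ and $U(X'/Z')$, by definition or by \eqref{meets}. It remains to treat the case where $B$ is a point.

\emph{A weak Fano model.}
Here $\rho(Y_i)=2$. The variety $Y_0$ has a $K$-negative extremal contraction onto $X$ or $Z$, which is divisorial or of fibre type. Let $N$ be the pullback of an ample class under it. Define $N'$ on $Y_k$ in the same way, and identify the spaces $N^1(Y_i)$.

If $N$ and $N'$ are proportional, they define the same rational map. Then either the link is an isomorphism of Fano threefolds, or it identifies the fibrations over $Z$ and $Z'$. In both cases $U(X/Z)=U(X'/Z')$.

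Otherwise write $-K_{Y_0}\equiv\alpha N+\beta N'$. The class $N'$ is mobile, and the curves contracted on $Y_0$ cover at least a divisor. So one such curve $C$ has $N'\cdot C\ge0$. Since $N\cdot C=0$ and $-K_{Y_0}\cdot C>0$, we get $\beta>0$. By symmetry $\alpha>0$. Consecutive nef cones of the $Y_i$ share a ray, so together they cover the cone spanned by $N$ and $N'$. Hence $-K_Y$ is nef and big for some $Y=Y_i$. The class $w=(-K_Y)_S$ is nef, with
\[
w^2=(-K_Y)^3\ge r^{-3}.
\]
Put $x=w/\sqrt{w^2}\in\HH$. We will show that $x$ lies in the component of $\T_{c_1}$ containing $U(X/Z)$. By symmetry this completes the proof.

\emph{A bound on $X$.}
If $\dim Z\le1$, we have already defined a nef Cartier divisor $H$ on $X$. If $\dim Z=2$, then $Z$ is a rational surface of Picard rank one, with Du Val singularities by \cite[Theorem 1.2.7]{MP}. So $-K_Z$ is ample and Cartier, with $K_Z^2\le9$, and we put $H=\pi^*(-K_Z)$. In all cases
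\begin{equation}\label{bound}
K_X^2\cdot H\le b_1 .
\end{equation}
Indeed, the left side is at most $rb$ if $\dim Z=0$, and at most $9$ if $\dim Z=1$. If $\dim Z=2$, take a general curve $C\in|-mK_Z|$ with $m\gg0$. Then $\Sigma=\pi^{-1}(C)$ is a smooth surface, birationally ruled over $C$, so
\[
K_X^2\cdot\Sigma-4C^2=K_\Sigma^2\le8(1-g(C))=-4(K_Z+C)\cdot C .
\]
This gives $K_X^2\cdot H\le4K_Z^2\le36$.

\emph{Comparison of $X$ and $Y$.}
Let $p\colon\hat X\to X$ and $q\colon\hat X\to Y$ be a common resolution on which the transform $\hat D$ of $D$ is smooth. The map $Y\dashrightarrow X$ extracts no divisor, so $E=p^*(-K_X)-q^*(-K_Y)$ is $p$-exceptional. Since $-E$ is $p$-nef, the negativity lemma gives $E\ge0$. The divisor $\hat D$ is not a component of $E$. Hence, with $v=H_S$,
\[
0\le E\cdot p^*H\cdot\hat D=K_X^2\cdot H-w\cdot v .
\]
The class $v\in L$ is nonzero and nef. By \eqref{bound},
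\[
\|v\|_x^2\le2(w\cdot v)^2/w^2\le2r^3b_1^2=c_1^2 .
\]
So $x\in U_v$. The convex set $U_v\subset\T_{c_1}$ equals $U(X/Z)$, or meets it by \eqref{meets}.
\end{proof}

\section{Arbitrary rationally connected threefolds}\label{sec:gen}

Besides anticanonical pairs, one further case will arise: K3 fibrations having $D$ as a fibre. We treat it first.

\begin{proposition}\label{pencil}
There is an absolute constant $c_2$ with the following property. Let $(X,D)$ be a K3 pair and $f\colon X\to\PP^1$ a morphism with connected fibres and general fibre $F$. Assume that $f^*(0)=D$ and $K_X\sim_\QQ-aF$ with $0<a<1$. If $g\in\Aut(S)$ is induced by $\phi\in\Bir(X)$ with $f\circ\phi=f$, then $g$ stabilizes a component of $\T_{c_2}$.
\end{proposition}

\begin{proof}
The fibre $F$ is smooth and lies in the smooth locus of $X$. It has $K_F\equiv0$ and $\chi(\OO_F)=\chi(\OO_D)=2$, so it is a K3 surface. Let $M$ be the image of $\Cl(X)\to\Pic F$. It is a hyperbolic lattice.

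\emph{Step 1: $a$ lies in a fixed finite set.}
The Riemann--Roch formula for terminal threefolds \cite[\S10]{Re} says
\[
24\chi(\OO_X)=-K_X\cdot c_2(X)+\sum_i\Bigl(r_i-\frac1{r_i}\Bigr),
\]
where the $r_i\ge2$ are the indices in the basket of $X$. Here $\chi(\OO_X)=1$ and $F\cdot c_2(X)=24$. So $\sum(r_i-1/r_i)=24(1-a)<24$, which leaves finitely many possibilities.

\emph{Step 2: $M$ lies in a fixed finite set of lattices.}
We use \cite[Theorem 1.6]{CDHJS}: for fixed $\epsilon,\delta>0$, the rationally connected $\epsilon$-lc Calabi--Yau pairs of dimension three, with nonzero boundary whose coefficients are at least $\delta$, are log bounded up to isomorphism in codimension one. By Step 1 this applies to the $(1-a)$-lc pairs $(X,aF)$.

So $X$ is isomorphic in codimension one to a normal variety $X^\flat$ in a fixed projective space, such that $X^\flat$ and the transform $F^\flat$ of $F$ have bounded degree. The degree of $F^\flat$ does not depend on the choice of fibre. Let $X^\circ\subset X$ be a smooth open set, with complement of codimension at least two, that embeds in $X^\flat$. Choose the general fibre $F$ again, so that $F\setminus X^\circ$ is finite.

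The pairs $(X^\flat,F^\flat)$ form a bounded family. Apply resolution of singularities, generic smoothness and Noetherian induction. We obtain finitely many smooth projective families of pairs, over connected bases, whose fibres include a resolution $(\tilde X,\tilde F)$ of each $(X^\flat,F^\flat)$. We take the resolutions to be isomorphisms wherever $X^\flat$ and $F^\flat$ are smooth, in particular over $X^\circ$. After further stratification and finite base change, the contractions $\sigma\colon\tilde F\to F$ to the minimal models also vary in smooth families. By Ehresmann's theorem, the image of
\[
H^2(\tilde X,\ZZ)\longrightarrow H^2(\tilde F,\ZZ)\xrightarrow{\ \sigma_*\ }H^2(F,\ZZ)
\]
belongs to finitely many isometry classes.

This image is $M$. Indeed, $H^2(\tilde X,\ZZ)=\Pic\tilde X$ by rational connectedness, and the map above is the composite
\[
\Pic\tilde X\twoheadrightarrow\Pic X^\circ=\Cl(X)\to\Pic(F\cap X^\circ)=\Pic F .
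\]

\emph{Step 3: flops.}
Since $X$ is a minimal model over $\PP^1$, the map $\phi$ is a composition of flops over $\PP^1$ followed by an isomorphism \cite{Ko}:
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_k\cong X .
\]
The flops do not affect the general fibre. They are crepant for $K_X+D$, so each $(X_i,D_i)$ is a K3 pair with the induced marking. The divisor $D_i$ is Cartier and has Du Val singularities. Hence $X_i$ is Gorenstein along $D_i$, and every Weil divisor on $X_i$ is Cartier there \cite[Lemma 5.1]{Ka1}.

Let $M_i\subset L$ be the image of $\Cl(X_i)$ under $H\mapsto H_S$. It is hyperbolic. On $X_i$ we have
\[
H_S\cdot H'_S=H\cdot H'\cdot D_i=H\cdot H'\cdot F .
\]
So $M_i$ and $M$ are both the quotient of $\Cl(X_i)$ by the radical of this form, and $M_i\cong M$. By Step 2 and \eqref{mink}, $\HH(M_i)\subset\T_{c_2}$ for an absolute constant $c_2$.

An ample divisor on the common small contraction of $X_i$ and $X_{i+1}$ pulls back to a nef and big class in $M_i\cap M_{i+1}$. Thus $\HH(M_i)$ meets $\HH(M_{i+1})$. Finally $M_k=g^*M_0$. So $g$ stabilizes the component containing $\HH(M_0)$.
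\end{proof}

\begin{proposition}\label{general}
Let $c_3=\max(c_1,c_2)$. If $g\in\Aut(S)$ is extendable and has positive entropy, then a positive power of $g$ stabilizes a component of $\T_{c_3}$.
\end{proposition}

\begin{proof}
A loxodromic isometry fixes no nonzero class of nonnegative square. So no positive power of $g$ fixes a nonconstant rational function on $S$. For the same reason, a $g$-periodic irreducible curve is a $(-2)$-curve. If there is one, a power of $g$ preserves its wall, which lies in $\T_{\sqrt2}$, and we are done. So assume that $g$ has no periodic curve. Let $\phi\in\Bir(V)$ induce $g$ on $D\subset V$.

\emph{Step 1: a log minimal model.}
After blowing up, $D$ is smooth. Then $a(E,V,D)\ge0$ for all $E\ne D$. Since $H^1(V,K_V)=0$, the $2$-form on $D$ lifts to a section of $K_V+D$. So the $(K_V+D)$-MMP ends with a minimal model $(X,D)$. The divisor $D$ survives, because contracted divisors are uniruled \cite{Ka2}.

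Discrepancies do not decrease, so $a(E,X,0)\ge a(E,X,D)\ge0$ for all $E\ne D$. A $\QQ$-factorial terminalization of $X$ extracts only divisors for which both numbers are zero. We may therefore assume that $X$ is $\QQ$-factorial and terminal. By log abundance \cite{KMM}, $K_X+D$ is semiample. Let $f\colon X\to Z$ be the associated contraction.

\emph{Step 2: $\dim Z\le1$, and $f(D)$ is a point.}
For $n$ sufficiently divisible, $H^0(X,n(K_X+D))$ is the space of rational $n$-canonical forms of order at least $-n$ along $D$ and at least $0$ along every other divisorial valuation. So $\phi$ preserves this space. Since the linear system is free, $n\,a(E,X,D)$ is the least order along $E$ of a form in it. Hence $\phi$ is crepant for $(X,D)$.

By \cite[Theorem 1.1]{FG}, the crepant birational self-maps of a projective lc pair with semiample log canonical divisor act on this space through a finite group. Replacing $\phi$ and $g$ by powers, we may assume $f\circ\phi=f$.

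Let $k\subset\CC(S)$ be the residue field of the restriction of $\operatorname{ord}_D$ to $\CC(Z)$. Then $g$ acts trivially on $k$, so $k=\CC$. In particular $f(D)$ is a point, and $(X,D)$ is a K3 pair. The transcendence degree of a residue field extension is at most that of the field extension, so
\[
2=\operatorname{trdeg}\bigl(\CC(S)/k\bigr)\le\operatorname{trdeg}\bigl(\CC(X)/\CC(Z)\bigr)=3-\dim Z .
\]
Thus $Z$ is a point or $\PP^1$.

Now run a $K_X$-MMP over $Z$ and replace $X$ by the result. Every step is crepant for $K_X+D$, and $D$ is not contracted. So we still have a K3 pair.

\emph{Step 3: $Z$ is a point.}
Then $K_X+D$ is numerically trivial and has a section, so $K_X+D\sim0$. The MMP has ended with a Mori fibre space, and Proposition \ref{invariant} applies.

\emph{Step 4: $Z=\PP^1$.}
Now $K_X$ is numerically trivial on the general fibre $F$, so the MMP has ended with $K_X\equiv_f-D$ nef over $Z$. The fibres are connected, so $D$ is the whole support of its fibre. Choose a coordinate $t$ on $\PP^1$ with $f^*(0)=mD$. We claim that $m=1$.

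Let $X'$ be the normalization of $X$ in $\CC(X)(t^{1/m})$, and let $D'$ be the reduced preimage of $D$. The map $X'\to X$ has degree $m$, and it is \'etale in codimension one over $t\ne\infty$. So $(X',D')$ is plt there, and $D'$ is normal \cite[5.20, 5.51]{KM}. It is also connected, being the support of a fibre of the base-changed fibration. Hence $D'$ is irreducible, of degree $m$ over $D$.

The map $\phi$ lifts to $X'$ by fixing $t^{1/m}$, and the lift preserves $D'$. Therefore the branch curve of the normalization of $S$ in $\CC(D')$ is $g$-invariant. By our assumption it is empty. Purity of the branch locus and $\pi_1(S)=1$ give $m=1$.

So $f^*(0)=D$, and $K_X\sim_\QQ-aF$ for some $a\in\QQ$. We have $a>0$ because $X$ is terminal and uniruled. We have $a<1$ because $K_X+D$ is the pullback of an ample $\QQ$-divisor on $Z$. Proposition \ref{pencil} applies.
\end{proof}

\section{Proofs of the main theorems}

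\begin{proof}[Proof of Theorem \ref{C}]
Take $R=\max(R_0,\log c_3)$ and $c_*=c(R)$. Then $\T_{c_3}\subset\Omega$.

(1) By Proposition \ref{general}, a positive power of $g$ stabilizes a component of $\Omega$. Apply Proposition \ref{qc}(3) to the group it generates.

(2) By Proposition \ref{invariant}, the points $h/2$ and $h'/2$ lie in the same component of $\T_{c_1}$. Apply Proposition \ref{qc}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) If $\rho=2$ and $g$ has infinite order, then $L$ does not represent zero, and $g$ is loxodromic with axis $\HH$. If $g$ is extendable, Theorem \ref{C} gives $\T_{c_*}=\HH$, and Lemma \ref{escape} bounds $|\det L|$.

(2) Assume $|\det L|>d(c_*)$. Let $\mathcal U$ be the set of pairs of distinct points of $\partial\HH$ whose geodesic is not contained in $\T_{c_*}$. It is open and $\Gamma$-invariant. By Proposition \ref{leave}, $\Gamma$ is non-elementary and $\mathcal U$ meets $\Lambda\times\Lambda$, where $\Lambda$ is the limit set of $\Gamma$. Nonzero powers of a loxodromic element have the same axis. So by Theorem \ref{C}, it suffices to show that, with probability tending to $1$, a random word is loxodromic with its pair of fixed points in $\mathcal U$.

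Let $(\gamma_i)_{i\in\ZZ}$ be the images in $\Gamma$ of independent uniformly chosen generators, and fix $o\in\HH$. By Furstenberg's convergence theorem (see \cite[Theorem 1.1]{MT}), the limits
\[
\xi^+=\lim_n\gamma_1\gamma_2\cdots\gamma_no,\qquad\xi^-=\lim_n\gamma_0^{-1}\gamma_{-1}^{-1}\cdots\gamma_{-n}^{-1}o
\]
exist in $\Lambda$ almost surely. They are independent and have the same law $\mu$. The support of $\mu$ is closed and $\Gamma$-invariant, so it equals $\Lambda$. Thus $(\mu\otimes\mu)(\mathcal U)>0$. Shifting the sequence $(\gamma_i)$ replaces $(\xi^+,\xi^-)$ by $\gamma_1^{-1}(\xi^+,\xi^-)$. Ergodicity of the shift therefore gives $(\mu\otimes\mu)(\mathcal U)=1$.

Put $w_n=\gamma_1\cdots\gamma_n$ and $m=\lfloor n/2\rfloor$. In the compact space $\overline\HH\times\overline\HH$, the distance between
\[
(w_no,\ w_n^{-1}o)\quad\text{and}\quad(\gamma_1\cdots\gamma_mo,\ \gamma_n^{-1}\cdots\gamma_{m+1}^{-1}o)
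\]
tends to zero in probability. The entries of the second pair are independent. So $(w_no,w_n^{-1}o)$ converges in law to $\mu\otimes\mu$.

Finally, if isometries $g_j$ satisfy $g_j^{\pm1}o\to\zeta^\pm\in\partial\HH$ with $\zeta^+\ne\zeta^-$, then $g_j$ is eventually loxodromic and its fixed points tend to $\zeta^\pm$. Hence $\mathcal U$ has an open neighbourhood $\mathcal U'$ in $\overline\HH\times\overline\HH$ such that every isometry $w$ with $(wo,w^{-1}o)\in\mathcal U'$ is loxodromic with its pair of fixed points in $\mathcal U$. By the portmanteau theorem, $(w_no,w_n^{-1}o)\in\mathcal U'$ with probability tending to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\mathcal F$ be the finite set of isometry classes of even hyperbolic lattices of rank at most $20$ with $|\det|\le d_0$. If $\Cr(S)$ has finite index, it contains a positive power of every automorphism. For $\rho\ge3$, Theorem \ref{B}(2) then forces $\Pic S\in\mathcal F$.

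For (1), recall also that a quartic with $\rho=1$ has $\Aut(S)=1$, and that a quartic with $\rho=2$ and $\Cr(S)\ne1$ has $|\det\Pic S|\le57$ \cite{APZ}.

For (2), a K3 surface with $\rho=20$ is determined by its oriented transcendental lattice, a binary form of determinant $|\det\Pic S|$. So only finitely many surfaces occur. Each has finitely many ample classes of square $4$ up to automorphisms \cite{St}.
\end{proof}

\section{Examples}\label{sec:ex}

The first example uses classical de Jonqui\`eres maps. It shows that exceptional lattices occur in every rank in Theorem \ref{B}(2).

\begin{proposition}
For every $3\le\rho\le20$ there are a K3 surface $S$ of Picard rank $\rho$ and a birational model $D\subset\PP^3$ of $S$ on which every automorphism of $S$ is induced by a Cremona transformation.
\end{proposition}

\begin{proof}
By \cite{Ni1}, in each such rank there is a K3 surface with an involution $\iota$ that has rational quotient and acts as $1$ on $\Pic S$ and as $-1$ on the transcendental lattice. This involution is central in $\Aut(S)$. Write $\CC(S)=K(\sqrt q)$ with $K=\CC(S)^\iota$. Each $g\in\Aut(S)$ preserves $K$ and sends $\sqrt q$ to $u_g\sqrt q$ for some $u_g\in K$.

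Extend $g$ from $K$ to $K(y)\cong\CC(\PP^3)$ by $y\mapsto u_gy$. The extension preserves the divisorial valuation defined by $y^2-q$, and induces $g$ on its residue field $\CC(S)$. Since $S$ is not ruled, the centre of this valuation on $\PP^3$ is a divisor $D$.
\end{proof}

The second example shows that $\Cr(S)$ can be very large and still have infinite index. It uses elliptic pencils coming from lines, an idea taken from \cite{Og2}.

\begin{proposition}
There are infinitely many projectively inequivalent smooth quartics with $\rho=20$ such that $\Cr(S)$ has infinite index in $\Aut(S)$, while the Zariski closure of its image in $\mathrm O(L_\CC)$ contains $\mathrm{SO}(L_\CC)$.
\end{proposition}

\begin{proof}
Smooth quartics containing two skew lines $\ell_1,\ell_2$ have $17$ moduli. Each class $f_i=h-\ell_i$ defines a pencil of plane cubics with the other line as a section. For a very general such quartic,
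\[
\Pic S=\langle h,\ell_1,\ell_2\rangle\cong U\oplus\langle-20\rangle,
\]
where $U$ is the unimodular plane spanned by $f_i$ and the section. So all fibres of both pencils are irreducible. This condition is Zariski open. The points with $\rho=20$ are dense in the period domain, so infinitely many inequivalent quartics with $\rho=20$ satisfy it. For them, both Mordell--Weil groups have rank $18$ by the Shioda--Tate formula.

Projection from $\ell_i$ identifies $\PP^3$ birationally with a plane over $\CC(t)$, in which $S$ becomes a smooth cubic $E$. Projection from a rational point $p\in E$ defines an involution of $E$. It extends birationally to the plane, because a point of degree two on a projective line can be written $y^2=q$ and is then preserved by $y\mapsto-y$. The product of the involutions for $p$ and $p'$ is translation by $\pm(p-p')$. So $\Cr(S)$ contains both Mordell--Weil groups.

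Up to finite index, these groups act as full lattices of translations on the $18$-dimensional horospheres centred at $f_1$ and $f_2$. Their Zariski closures thus contain two opposite horospherical subgroups, which generate $\mathrm{SO}(L_\CC)$. By Theorem \ref{A}(2), $\Cr(S)$ has infinite index for all but finitely many of these quartics.
\end{proof}

\end{document}
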